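# Universality of the planar Ising critical point under arbitrary weak local interactions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We add to the square-lattice Ising model an arbitrary small periodic interaction with exponential decay. The interaction need not be ferromagnetic, planar, spin-flip symmetric, or invariant under any rotation or reflection. We prove that tuning the temperature and the magnetic field gives a critical point with a unique Gibbs measure. At this point the correlations of all local observables converge, after a linear change of coordinates, to those of the Ising conformal field theory. The singular part of the pressure is that of a nearest-neighbour ferromagnet. The proof turns the classification of lattice fields by Chelkak, Izyurov and Kytölä into a contraction estimate for a real-space renormalization group.

## 1. Results

### 1.1 Statements

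An *$\ell$-block* is a set $\ell y+[0,\ell)^2$ with $y\in\mathbb Z^2$. A *polymer* $X$ is a finite nonempty connected union of blocks, where blocks touching at a corner are adjacent. Let $|X|$ be its number of blocks. An *interaction at scale $\ell$* is a family $\Phi=(\Phi_X)$, where $\Phi_X$ is a function of the spins in $X$, such that

$$\|\Phi\|=\sup_{B\text{ block}}\ \sum_{X\supset B}e^{|X|}\|\Phi_X\|_\infty<\infty .$$

Fix an even integer $q$. Let $U$ be a real interaction at scale $q$, invariant under translations by $q\mathbb Z^2$. Every periodic finite-range interaction has this form for some $q$. We study spins $\sigma\in\{\pm1\}^{\mathbb Z^2}$ with formal weight

$$\exp\Big(\beta\sum_{x\sim y}\sigma_x\sigma_y+h\sum_x\sigma_x+\sum_XU_X(\sigma)\Big).\tag{1}$$

Let $\beta_0=\frac12\log(1+\sqrt2)$, and write $F^x$ for the translate of a function $F$ by $x$. For $\tau\in\mathbb C$ near $i$, put

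$$A_\tau x=\frac{(x_1+x_2)+\tau(x_2-x_1)}{1-i},\qquad\text{so that } A_ix=x_1+ix_2 .$$

**Theorem 1.** There is $\eta_0(q)>0$ with the following property. For every $U$ with $\|U\|<\eta_0$ there are $\beta_c,h_c,\tau$, tending to $\beta_0,0,i$ as $\|U\|\to0$, such that:

1. At $(\beta_c,h_c)$ the model (1) has a unique Gibbs measure $\nu$.
2. There are a linear functional $Z_\sigma$ on local functions, with $Z_\sigma(\sigma_0)>0$, and a nonzero linear functional $Z_\varepsilon$ on $\ker Z_\sigma$, for which the following holds. Let $F_1,\dots,F_n,G_1,\dots,G_m$ be local functions of $\nu$-mean zero, with $Z_\sigma(G_k)=0$. Let $x_j^\delta,y_k^\delta\in q\mathbb Z^2$, and suppose that $\delta x_j^\delta$ and $\delta y_k^\delta$ tend to distinct points $x_j$ and $y_k$ as $\delta\to0$. Then

$$\delta^{-n/8-m}\,\nu\Big(\prod_jF_j^{x_j^\delta}\prod_kG_k^{y_k^\delta}\Big)\to\prod_jZ_\sigma(F_j)\prod_kZ_\varepsilon(G_k)\,\Big\langle\prod_j\sigma_{A_\tau x_j}\prod_k\varepsilon_{A_\tau y_k}\Big\rangle_{\mathbb C}.$$

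The bracket is the full-plane spin–energy correlation of the Ising conformal field theory $M(4,3)$. In particular, the truncated spin two-point function is asymptotic to a positive multiple of $|A_\tau x|^{-1/4}$. The limit is spin-flip symmetric and Möbius covariant in the coordinate $A_\tau x$, although the model need have no symmetry besides periodicity.

Let $p_U(\beta,h)$ be the pressure of (1). Section 2 defines critical nearest-neighbour couplings $J_e(\tau)>0$, with $J_e(i)=\beta_0$. Let $p^\tau(t,h)$ be the pressure of the ferromagnet with couplings $J_e(\tau)+t$ and field $h$.

**Theorem 2.** In the setting of Theorem 1, there are $k_1,k_2,c>0$ and real $k_3,a_0,\dots,a_3$ such that, as $(t,h)\to0$,

$$p_U(\beta_c+k_1t,\ h_c+k_2h+k_3t)=p^\tau(t,h)+a_0+a_1t+a_2t^2+a_3h+O\big((|t|+|h|^{8/15})^{2+c}\big).$$

The term $k_3t$ is the field mixing predicted for liquid–gas critical points [RM].

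Suppose, for example, that the Hamiltonian is invariant under a quarter turn, as for an isotropic lattice gas with weak three-body forces. Then Theorem 1 forces $\tau=i$, so $p^\tau$ is the pressure of the ordinary Ising model. Hence $p_U$ has Onsager's singularity $t^2\log(1/|t|)$ along the line $h=0$ of Theorem 2. By [CGN] and convexity, the magnetization at $(\beta_c,h_c+h)$ differs from its critical value by a quantity of exact order $|h|^{1/15}$.

### 1.2 Previous results

For nearest-neighbour models, convergence of the primary fields is proved in [CHI], and of spins on isoradial graphs in [CIM]. Chelkak, Izyurov and Kytölä [CIK] identified all local lattice fields with the states of $M(4,3)$.

For non-integrable models, the following results all assume spin-flip symmetry.

- Pinson and Spencer [Sp], and Giuliani, Greenblatt and Mastropietro [GGM], proved universality of energy correlations under weak perturbations. This was extended to cylinders in [AGG].
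- Cava, Giuliani and Greenblatt [CGG] treated boundary spins.
- Aizenman, Duminil-Copin, Tassion and Warzel [ADTW] obtained an asymptotic Pfaffian structure for boundary spins of finite-range ferromagnets, without the exponents.

Bulk spin correlations are listed as an open problem in [G]. Rigorous tensor renormalization has been carried out near the high- and low-temperature fixed points [KR].

I also recall a 2026 announcement by OpenAI of bulk spin and energy universality for weak finite-range perturbations that are even and have the symmetries of the square. I have not been able to consult it. I use nothing from it and claim no priority for that case.

What is new here is stability with **no symmetry assumption**, together with uniqueness of the critical state, the scaling of arbitrary local observables, and the equation of state. Odd interactions lie outside the fermionic expansions of [Sp, GGM, AGG, CGG], because they have no local Grassmann representation.

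Our theorems concern small $U$ in the full plane. We make no claim about boundaries or about the coexistence line.

### 1.3 Method

Sections 3 and 4 prove an operator product expansion for the nearest-neighbour model that is uniform in the observable and in the boundary condition (Theorem 7). It shows that conditional expectation contracts every perturbation, apart from two relevant and two marginal directions. Sections 5 and 6 build a renormalization map on this fact. Section 7 removes the marginal directions by a degree argument, and Section 8 treats the pressure.

Renormalization by conditional expectations was used by Shen [Sh] for the dipole gas. Polymer renormalization with an adjustable reference measure goes back to Brydges and Yau [BY].

## 2. Reference models and known facts

Label the vertices and face centres $x$ of $\mathbb Z^2$ by $(m,n)=(x_1+x_2,x_2-x_1)\in\mathbb Z^2$. Choose $\varphi_1,\varphi_2\ge0$ small, with $\varphi_1\varphi_2=0$ and $\cos\varphi_2/\cos\varphi_1=|\tau|$. Embed these points so that the step $m\to m+1$ is $e^{i(-1)^m\varphi_1}$ and the step $n\to n+1$ is $e^{i\arg\tau+i(-1)^n\varphi_2}$.

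This is an isoradial embedding, equal to a multiple of $A_\tau$ up to a bounded error. Its critical Z-invariant couplings $J_e(\tau)$ are $2\mathbb Z^2$-periodic and continuous in $\tau$. They define the *reference model*, whose unique Gibbs measure we call $\mu$. Throughout, $\tau$ lies in a small closed disc around $i$, and constants are uniform in $\tau$.

Let $B_r=[-r,r]^2$. Let $P_R$ be the reference conditional expectation given the spins outside $B_R$. For functions, $\|\cdot\|$ is the supremum norm. "Even" and "odd" refer to the global spin flip.

### Random-cluster estimates

**(R)** Under any boundary condition, the annulus $B_{2\rho}\setminus B_\rho$ contains an open circuit with probability at least $c$, and likewise a dual circuit [Ch, Cor. 1.4]. Moreover $\|P_\rho\sigma_0\|\le C\rho^{-1/8}$, and the infinite-volume probability that $0$ is connected to $\partial B_\rho$ is at least $c\rho^{-1/8}$ [CIM].

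It follows that, for $F$ odd and supported in $B_\rho$, and for a large box $\Lambda$ with plus boundary conditions,

$$|\mathbb E^+_\Lambda F|\le C\rho^{1/8}\|F\|\,\mathbb E^+_\Lambda\sigma_0.\tag{2}$$

Indeed, only configurations connecting $B_\rho$ to $\partial\Lambda$ contribute to the left side. By FKG, such a connection extends to $0$, through a circuit and an arm, at cost $c\rho^{-1/8}$.

### Fermions

Consider a finite ferromagnetic model on a graph drawn on the sphere. A *corner* $c$ is an incident pair of a vertex $c^\circ$ and a face $c^\bullet$. Each edge lies in a *quad* whose four sides are corners.

For $n$ even, $\chi_{c_1}\cdots\chi_{c_n}$ denotes $\prod\sigma_{c_i^\circ}$ times the product of $e^{-2J_{xy}\sigma_x\sigma_y}$ over the edges crossed by dual paths pairing the $c_i^\bullet$. These paths are the *disorder lines*. For $V$ empty or a pair of vertices, put $\sigma_V=\prod_{v\in V}\sigma_v$ and

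$$\langle\cdot\rangle=\mathbb E[\,\cdot\,\sigma_V]/\mathbb E[\sigma_V],\qquad K(a,b)=\langle\chi_a\chi_b\rangle,\qquad K(a,a)=0.$$

With the standard sign conventions the following facts hold; see [CCK], [CHI, §2] and [CIK, §§3.1, 5.1].

**(F1)** For distinct corners, $\langle\chi_{c_1}\cdots\chi_{c_n}\rangle=\operatorname{Pf}K(c_i,c_j)$. Thus $\langle\cdot\rangle$ is a Gaussian state on the Grassmann algebra generated by the $\chi_c$. An even function of the spins in a connected set is represented by an even Grassmann polynomial in the corners at that set, in all correlations with insertions away from it.

**(F2)** The function $Y=K(\cdot,a)$ is a spinor: it changes sign around each face and each vertex outside $V$. On each quad, consecutive corners $b',b,b''$ satisfy

$$Y(b)=\cos\vartheta\,Y(b')+\sin\vartheta\,Y(b''),$$

where $\vartheta\in(0,\pi/2)$ depends on the coupling. In this relation $Y(a)$ is read as $+1$ on one side of $a$ and $-1$ on the other. A spinor satisfying the relation throughout a region, with no such pole, is *regular* there.

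For regular $Y,Z$, the form $Y(c)Z(c)$, oriented from $c^\circ$ to $c^\bullet$, is closed. Let $(Y,Z)_\gamma=\frac12\sum_{c\in\gamma}\pm Y(c)Z(c)$ be half its integral along a simple contour $\gamma$. If $Y$ is regular inside $\gamma$, then $(Y,K(\cdot,a))_\gamma$ equals $Y(a)$, $\frac12Y(a)$ or $0$, according as $a$ is inside, on, or outside $\gamma$.

On the reference lattices we also have the following.

**(F3)** [CS, Thm 3.12], [CIK, §3.1]. Let $Y$ be regular in a box of radius $\rho$, and let $H$ be the primitive of $Y^2$. Then $Y^2\le C\operatorname{osc}(H)/\rho$ at the centre. Locally bounded regular spinors on refining lattices have locally uniform subsequential limits $f$, which are holomorphic. Convergence means $Y(c)=\operatorname{Re}(\bar\varsigma_cf(c))+o(1)$, where $\varsigma_c$ is the standard phase of the corner. The normalized pairing converges to a fixed nonzero multiple of $\operatorname{Im}\oint fg\,dz$.

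**(F4)** [CIK, §§3.2, 3.5]. There are spinors, regular on the whole lattice, asymptotic to $z^d$ and to $iz^d$ for $d=0,1,2,\dots$. When $0\in V$ the same holds for $d=\frac12,\frac32,\dots$, and there is one more, asymptotic to $e^{i\pi/4}z^{-1/2}$. We call these spinors *monomials*, of *weight* $d+\frac12$. The errors are $O(|z|^{d-1})$. They come from Laplace's method for explicit integrals and are uniform when the rhombus angles are bounded below.

### Local fields

**(S)** [CIK, §2.4]. There is a linear surjection from local functions onto the state space of $M(4,3)$. Let $\Delta_F$, the *dimension* of $F$, be the lowest scaling dimension in the image of $F$, or $\infty$ if the image is zero. In a domain with plus boundary conditions, correlations of the fields $\delta^{-\Delta_F}F$ and $\delta^{-1/2}\chi$ converge locally uniformly to the correlations of their lowest components.

Even functions have dimension in $\mathbb Z$, and odd ones in $\mathbb Z+\frac18$. There are nine states of dimension less than $17/8$:

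| dimension | $0$ | $1/8$ | $1$ | $9/8$ | $2$ |
|---|---|---|---|---|---|
| states | $1$ | $\sigma$ | $\varepsilon$ | $\partial\sigma,\bar\partial\sigma$ | $\partial\varepsilon,\bar\partial\varepsilon,T,\bar T$ |

On the square lattice, $T$ and $\bar T$ are represented by linear combinations of $1$, nearest-neighbour products and diagonal products [CIK, §6.1].

Every nonzero homogeneous state has a nonzero correlation with some fermions in a disc. Indeed, a product of fermion modes sends it to a nonzero multiple of $1$ or $\sigma$ [CIK, §4.3], and the modes are contour integrals of fermions.

## 3. Fermions with arbitrary boundary conditions

**Lemma 3.** Let $Q$ be a box with free boundary conditions and arbitrary couplings in $[0,\infty]$, equal to the reference couplings in an interior box of radius $\rho$. Let $c$ be a corner at the centre of that box, and let $a$ be a corner of the outer face. Then $|\langle\chi_c\chi_a\rangle|\le C\rho^{-1/2}$, with $V=\emptyset$.

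*Proof.* By continuity we may assume that the couplings lie in $(0,\infty)$. Let $Y=K(\cdot,a)$. Following Smirnov, define $H$ by $H(b^\bullet)-H(b^\circ)=Y(b)^2$. Its minimum is attained at a vertex.

Let $v\ne a^\circ$ be such a vertex. The spinor $Y$ changes sign around $v$. If it does not vanish at all corners of $v$, some quad has corners $b,b'$ at $v$ with $Y(b)Y(b')\le0$, the two values not both zero. Then (F2) gives $|Y(b'')|>|Y(b)|$. Since $b''$ and $b$ share a face, $H(b''^\circ)<H(v)$, which is impossible.

So $Y$ vanishes on the quads at $v$, and the neighbours of $v$ are minima too. Hence $\min H=H(a^\circ)$. Dually, $\max H=H(a^\bullet)$. Thus $\operatorname{osc}H=1$, and (F3) applies. ∎

**Lemma 4.** Let $\rho'\ge\rho\ge\rho_0$, where $\rho_0$ is a large constant. Let $c_1,\dots,c_n$ be distinct corners in $B_{\rho'}\setminus B_\rho$ at mutual distances at least $d\le\rho$, with disorder lines in that annulus. Fix arbitrary spins $\zeta$ in $B_{\rho/4}$ and outside $B_{4\rho'}$. Then

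$$\big|\mathbb E[\chi_{c_1}\cdots\chi_{c_n}\mid\zeta]\big|\le C^{n+1}\max(d,1)^{-n/2}.$$

*Proof.* Give the sign $-$ to the edges crossed by disorder lines, and $+$ to the others. The expectation is $N/Z$, where

$$N=\sum_{\omega,\sigma}w(\omega)\prod_i\sigma_{c_i^\circ}.$$

Here $w$ is the Bernoulli weight with parameters $1-e^{-2J_e}$. The spins must agree with $\zeta$, and $\sigma_x\sigma_y$ must equal the sign of $xy$ for every edge $xy\in\omega$. The sum $Z$ is the same with all signs $+$ and no insertion. Call a set of open edges *compatible* if spins satisfying these constraints exist. This is a decreasing property.

*Step 1: one fermion.* Suppose that $d$ exceeds a large constant. Let $Q$ be the box of radius $d/4$ around $c=c_i$, and fix spins $\xi$ on $\partial Q$. Let $N_\xi$ be the corresponding signed sum in $Q$. Let $\phi$ be the wired random-cluster measure in $Q$, with partition function $Z^{\rm w}$. Let $\mathcal A_\xi$ be the event that the clusters meeting $\partial Q$ are compatible with $\xi$. We claim that

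$$|N_\xi|\le Cd^{-1/2}Z^{\rm w}\phi(\mathcal A_\xi).\tag{3}$$

By (R), there is a concentric box $B$ of radius $d/C$ such that $Q\setminus B$ is crossed with probability at most $1/8$ under every boundary condition. Fix the configuration $\omega'$ on the edges outside $B$. It contributes to $N_\xi$ only on the event $\mathcal C$ that it is compatible.

Suppose that $k$ clusters of $\omega'$ join $\partial Q$ to $B$, and choose a vertex $y_m\in\partial Q$ in each. Let $\langle\cdot\rangle'$ be the free Ising model in $Q$ with the couplings outside $B$ set to $\infty$ or $0$ according to $\omega'$. The ratio of the contributions of $\omega'$ to $N_\xi$ and to $Z^{\rm w}$ is

$$\Big\langle\chi_c\prod_{m\le k}\frac{1+\xi_{y_m}\sigma_{y_m}}2\Big\rangle'\Big/\Big\langle\prod_{m\le k}\frac{1+\sigma_{y_m}}2\Big\rangle',$$

where the disorder line of $\chi_c$ ends on the outer face.

The denominator is at least $2^{-k}$ by Griffiths' inequality. Expand the numerator. Only odd products of the $\sigma_{y_m}$ contribute, and each such term is, up to sign, a correlation of $\chi_c$ with fermions on the outer face. Expand its Pfaffian along the row of $c$. The entries of this row are $O(d^{-1/2})$ by Lemma 3. The minors are spin correlations, of modulus at most $1$. So the ratio has modulus at most $Ck2^kd^{-1/2}$.

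Under $\phi(\cdot\mid\mathcal C)$, reveal the $\omega'$-clusters of the vertices of $\partial Q$ one at a time. At each stage the unexplored edges follow a random-cluster measure conditioned on a decreasing event. Outside $B$ they are therefore dominated by the measure with $B$ and $\partial Q$ wired together. Thus $\phi(k\ge j\mid\mathcal C)\le8^{-j}$, which gives $|N_\xi|\le Cd^{-1/2}Z^{\rm w}\phi(\mathcal C)$.

If $\mathcal C$ holds and $Q\setminus B$ is not crossed, then $\mathcal A_\xi$ holds. FKG gives $\phi(\mathcal A_\xi)\ge\frac78\phi(\mathcal C)$, and (3) follows.

*Step 2: all fermions.* The boxes $Q_i$ around the $c_i$ are disjoint. Apply (3) in each, and sum over the remaining spins and edges.

The result is $(Cd^{-1/2})^n$ times a positive sum over $\omega$. In that sum, a cluster in the interior of some $Q_i$ has weight $2$. Any other cluster avoiding the fixed spins has weight at most $2$. The clusters meeting the fixed spins must be compatible.

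Now let $\phi$ and $Z^{\rm w}$ refer to the wired measure in $B_{4\rho'}\setminus B_{\rho/4}$. Let $\mathcal C'$ be the event that the open edges in the two shells $B_{\rho/2}\setminus B_{\rho/4}$ and $B_{4\rho'}\setminus B_{2\rho'}$ are compatible. We have shown that

$$|N|\le C^n\max(d,1)^{-n/2}Z^{\rm w}\phi(\mathcal C').$$

For bounded $d$ this holds directly, without Step 1.

All signs in the shells are $+$. If $\mathcal C'$ holds and neither shell is crossed, no open path joins fixed spins of opposite sign. By FKG and (R), $Z\ge cZ^{\rm w}\phi(\mathcal C')$. ∎

## 4. A uniform operator product expansion

Work in a box $\Lambda$ much larger than all other scales, with its boundary merged into one vertex $y$. There are two sectors.

- For even functions, take $V=\emptyset$ and $\kappa=0$.
- For odd functions, take $V=\{0,y\}$ and $\kappa=1/8$.

Let $F$ be supported near $0$ and $G$ far from $0$, both with the parity of the sector. Let $F',G'$ be the Grassmann representatives of $F,G$ in the even sector, and of $\sigma_0F,\sigma_yG$ in the odd sector. Then

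$$\mathbb E[FG]=\mathbb E[\sigma_V]\,\langle F'G'\rangle .$$

### 4.1 Contour estimates

Take the setting of Lemma 4, with $F$ supported in $B_{\rho/4}$ and $G$ outside $B_{4\rho'}$. Write $M$ for the bound in that lemma. Then

$$|\langle\chi_{c_1}\cdots\chi_{c_n}F'\rangle|\le CM\rho'^{\,\kappa}\|F\|,\qquad \mathbb E[\sigma_V]\,|\langle\chi_{c_1}\cdots\chi_{c_n}G'\rangle|\le CM\rho^{-\kappa}\,\mathbb E|G|.\tag{4}$$

In the even sector this is immediate. In the odd sector, the first bound is (2) applied to $P_{4\rho'}(\chi_{c_1}\cdots\chi_{c_n}F)$. The second follows by replacing $\sigma_0$ with $P_{\rho/8}\sigma_0$.

Taking $F=1$ or $F=P_{\rho/8}\sigma_0$ gives, for each fixed $s\geq 2$,

$$|K(a,b)|\le C_s/\rho\qquad\text{if }a,b\in B_{s\rho}\setminus B_\rho\text{ and }|a-b|\ge\rho/s.\tag{5}$$

For a function $Y$ of $n$ corners, put

$$N_\rho(Y)=\rho^{n/2}\max_{c_i\in B_{2\rho}\setminus B_\rho}|Y(c_1,\dots,c_n)|,\qquad \partial_Y=\sum_aY(a_1,\dots,a_n)\,\partial_{a_1}\cdots\partial_{a_n},$$

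where $\partial_a$ is the Grassmann derivative. Let $F$ be supported in $B_{\rho/4}$ and $G$ outside $B_{8\rho}$. In each variable, let $Y$ be regular in $B_{2\rho}$ and $Z$ regular outside $B_\rho$. We claim that

$$\begin{aligned}|\langle\partial_YF'\rangle|&\le C^{n+1}n^{n/2}\rho^{\kappa}N_\rho(Y)\|F\|,\\ \mathbb E[\sigma_V]\,|\langle\partial_ZG'\rangle|&\le C^{n+1}n^{n/2}\rho^{-\kappa}N_\rho(Z)\,\mathbb E|G|.\end{aligned}\tag{6}$$

First take $Y=Y_1\otimes\dots\otimes Y_n$. Choose nested or equal contours $\gamma_i$ of length $O(\rho)$ around the annulus $B_{2\rho}\setminus B_\rho$, and set $\psi_i=(Y_i,\chi)_{\gamma_i}$. By (F2), $\langle\psi_i\chi_a\rangle=Y_i(a)$ for each variable $\chi_a$ of $F'$. Also, $\langle\psi_i\psi_j\rangle$ is a multiple of $(Y_i,Y_j)=0$. Wick's rule gives

$$\langle\partial_YF'\rangle=\pm\langle\psi_1\cdots\psi_nF'\rangle .$$

By linearity, this contour formula holds for every $Y$ that is regular in each variable.

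If $n\le c\rho$, space the contours at distance of order $\rho/n$. Otherwise take them all equal; terms with a repeated corner then vanish. In both cases (4) gives the first line of (6). The second line is the same argument on the other side of the contours on the sphere.

### 4.2 Taylor expansion

Let $p_1,\dots,p_m$ be the monomials of the sector with weights $w_k\le3$.

**Lemma 5.** For $\rho_0\le r\le R$ there are linear functionals $a_k$ of the restriction of $Y$ to $B_{2r}\setminus B_r$ such that every $Y$ regular in $B_{2R}$ satisfies

$$|a_k(Y)|\le CR^{-w_k}N_R(Y),\qquad N_r\Big(Y-\sum_ka_k(Y)p_k\Big)\le C(r/R)^3N_R(Y).$$

*Proof.* We use the compactness iteration of Avellaneda and Lin [AL]. Normalize $N_R(Y)=1$. By (F2) and (5), $N_\rho(Y)\le C_s$ for $R/s\le\rho\le R$.

As $R\to\infty$, (F3) gives subsequential limits $f$ of the rescaled spinors $R^{1/2}Y$, holomorphic away from $0$. The pairing of $Y$ with every monomial vanishes. In the even sector this removes all negative powers from the Laurent series of $f$. In the odd sector it removes all of them except a real multiple of $e^{i\pi/4}z^{-1/2}$. So $f$ is a real combination of the limits of $p_1,\dots,p_m$, plus $O(|z|^3)$, with uniform bounds.

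Fix $s$ large. By contradiction, for all large $R$ there is $p=\sum b_kp_k$ with $|b_k|\le CR^{-w_k}$ and

$$N_{R/s}(Y-p)\le Cs^{-7/2}\le\tfrac12s^{-3}.$$

Apply this to $Y-p$ at scale $R/s$, and continue down to scale $r$. The coefficients at step $j$ are at most $C2^{-j}R^{-w_k}$. Summing them gives both bounds, for some choice of coefficients.

Finally, by (F4) the functions $r^{-w_k}p_k$ are uniformly independent in the norm $N_r$. There is a projection onto their span with norm at most $m$. Define the $a_k$ by this projection. This changes the $k$-th coefficient by at most $Cr^{-w_k}(r/R)^3\le CR^{-w_k}$. ∎

### 4.3 Gluing

**Proposition 6.** There are nine linear functionals $\lambda_I$ on local functions, with exponents $\Delta_I$ as in the table of (S), such that for $1\le r\le R$ and $F$ supported in $B_r$,

$$|\lambda_I(F)|\le Cr^{\Delta_I}\|F\|,\qquad \|P_RF\|\le C\sum_IR^{-\Delta_I}|\lambda_I(F)|+C(r/R)^{17/8}\|F\|.\tag{7}$$

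*Proof.* Treat the two parities separately. We may change $r$ and $R$ by constant factors, and assume that $r$ and $R/r$ are large. So let $F$ be supported in $B_{r/4}$ and $G$ outside $B_{8R}$. Wick's rule gives

$$\langle F'G'\rangle=\sum_n\frac{\pm1}{n!}\sum_{a,b}\prod_{i\le n}K(a_i,b_i)\,\langle\partial_{a_1}\cdots\partial_{a_n}F'\rangle\langle\partial_{b_1}\cdots\partial_{b_n}G'\rangle,$$

with signs depending only on $n$.

Apply Lemma 5 to $K(\cdot,b)$ between the scales $r$ and $R/4$, using (5). This gives

$$K(a,b)=\sum_kp_k(a)q_k(b)+\tilde K(a,b),\qquad N_r(p_k)\le Cr^{w_k},\qquad N_R(q_k)\le CR^{-w_k}.$$

All these functions are regular in $a\in B_{2r}$ and in $b\notin B_R$. For $a\in B_{2r}\setminus B_r$ and $b\in B_{2R}\setminus B_R$ we have $|\tilde K(a,b)|\le C(rR)^{-1/2}(r/R)^3$.

Expand the products. By antisymmetry, each $p_k$ occurs at most once. Consider the terms with a set $I$ of monomials and $j$ factors $\tilde K$. Put $n=|I|+j$ and $\Delta_I=\kappa+\sum_{k\in I}w_k$. There are $n!/j!$ arrangements of these factors. Applying (6) in the variables $a$ and then in the variables $b$, their contribution to $\mathbb E[FG]$ is at most

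$$\frac{C^{n+1}n^n}{j!}\,(r/R)^{\Delta_I+3j}\,\|F\|\,\mathbb E|G|.$$

Since $|I|\le m$, we have $n^n/j!\le C^{j+1}$. So the terms with $j\ge1$ sum to $O((r/R)^3)\|F\|\,\mathbb E|G|$.

For $j=0$, only sets $I$ of even size contribute. Put $\lambda_I(F)=\langle\prod_{k\in I}\partial_{p_k}F'\rangle$, which does not depend on $r$ or $R$. By (6), it satisfies the first bound in (7), and its term contributes at most $CR^{-\Delta_I}|\lambda_I(F)|\,\mathbb E|G|$. The terms with $\Delta_I\ge17/8$ go into the error.

The weights are $\frac12,\frac12,\frac32,\frac32,\dots$ in the even sector and $0,1,1,2,2,\dots$ in the odd sector. The remaining sets $I$ therefore have exactly the nine listed exponents.

Now take $G=1_\zeta\pm1_{-\zeta}$, for a configuration $\zeta$ on the outer boundary of $B_{8R}$. Then $\mathbb E[FG]/\mathbb E|G|=P_{8R}F(\zeta)$, which gives the second bound. Finally let $\Lambda\uparrow\mathbb Z^2$ along a subsequence on which all the $\lambda_I(F)$ converge. ∎

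### 4.4 The nine fields

Define

$$E=\sigma_0\sigma_{e_1}+\sigma_0\sigma_{e_2},\qquad t_1=\sigma_0\sigma_{e_1}-\sigma_0\sigma_{e_2},$$

$$d_+=\sigma_0\sigma_{e_1+e_2},\qquad d_-=\sigma_{e_1}\sigma_{e_2},\qquad t_2=d_+-d_-,$$

and $D_kF=F^{qe_k}-F$ for $k=1,2$.

**Theorem 7.** For $\tau$ in a small disc around $i$, there are nine local functions $O_\alpha$:

$$1;\qquad O_\sigma=\sigma_0;\qquad O_\varepsilon=E-\mu(E);\qquad D_kO_\sigma;\qquad D_kO_\varepsilon,\ O_{T_k}.$$

Their dimensions $\Delta_\alpha$ are $0;\ \frac18;\ 1;\ \frac98;\ 2$, and $O_{T_k}\in t_k+\operatorname{span}(1,E)$. There are also linear functionals $c_\alpha$ with $c_\alpha(O_\beta)=\delta_{\alpha\beta}$. All these objects are continuous in $\tau$ and have definite parity. For $1\le r\le R$ and $F$ supported in $B_r$:

**(a)** $|c_\alpha(F)|\le Cr^{\Delta_\alpha}\|F\|$.

**(b)** If $\Delta\le17/8$ and $c_\alpha(F)=0$ whenever $\Delta_\alpha<\Delta$, then $\|P_RF\|\le C(r/R)^\Delta\|F\|$.

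**(c)** The common kernel of the $c_\alpha$ is $\mathcal I=\{F:\|P_RF\|=o(R^{-2})\}$. For $x\in\mathbb Z^2$,

$$F^{qx}-F\equiv\sum_kx_k\big(c_\sigma(F)D_kO_\sigma+c_\varepsilon(F)D_kO_\varepsilon\big)\pmod{\mathcal I}.$$

**(d)** For $\tau=i$, let $\mathcal Q$ be the space of local functions modulo $\mathcal I$, constants and all differences $F^x-F$. Then $c_\sigma,c_\varepsilon,c_{T_1},c_{T_2}$ are coordinates on $\mathcal Q$, and $\sigma_0,E,t_1,t_2$ form a basis of $\mathcal Q$. Moreover $d_++d_-=\varkappa E$ in $\mathcal Q$, for some real $\varkappa$.

*Proof. The filtration.* For $\Delta\le2$ we claim that

$$\bigcap_{\Delta_I\le\Delta}\ker\lambda_I=\{F:\|P_RF\|=o(R^{-\Delta})\}=\{F:\Delta_F>\Delta\}.\tag{8}$$

The first set is contained in the second by (7).

If $\Delta_F\le\Delta$, then by (S) some correlation of $F$ with $n$ fermions at distance of order $R$ has exact order $R^{-\Delta_F-n/2}$. By Lemma 4 this correlation is at most $CR^{-n/2}\|P_{cR}F\|$. So the second set is contained in the third.

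By (S), the third set has codimension $\#\{I:\Delta_I\le\Delta\}$, and the first has at most this codimension. This proves (8), for any family of functionals satisfying (7).

If $x$ is a period of the model, then $F^x-F$ has larger dimension than $F$. Indeed, by (8) the two functions $F^x$ and $F$ have the same dimension, and by (S) their leading correlations are equal.

*The case $\tau=i$.* The functions $\sigma_0$ and $O_\varepsilon$ have dimensions $\frac18$ and $1$, and two-point functions of exact order $|x|^{-1/4}$ and $|x|^{-2}$ [CHI]. Let $O$ be either of them, and $\Delta$ its dimension. By parity, $D_kO$ has dimension at least $\Delta+1$.

Suppose that a nonzero real combination of $D_1O$ and $D_2O$ had larger dimension. Applying a quarter turn, both $D_1O$ and $D_2O$ would have larger dimension. By (7) and (8), the increments of the two-point function of $O$ would then be $o(|x|^{-2\Delta-1})$. Summing along an axis gives a contradiction.

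Modulo higher dimensions, a quarter turn acts by $-1$ on $T$ and $\bar T$. A half turn therefore fixes them, while it acts by $-1$ on the $D_kO_\varepsilon$. So these four fields are independent and span dimension $2$.

It follows that $\mathcal Q$ has the basis $\sigma_0,E,\operatorname{Re}T,\operatorname{Im}T$, and that its quarter-turn invariants are spanned by $\sigma_0$ and $E$. The element $d_++d_-$ is invariant and even, so it is a multiple of $E$. The lattice formula for $T$ in (S) now shows that $\sigma_0,E,t_1,t_2$ span $\mathcal Q$.

*General $\tau$.* Order the functions $1;\ \sigma_0;\ E;\ D_k\sigma_0;\ D_kE,t_k$ in blocks, and call them $f_\alpha$. We have shown that, at $\tau=i$, the leading block minors of the matrix $(\lambda_I(f_\alpha))$ are nonzero.

The set of pairs $(\tau,(\lambda_I))$ satisfying (7), with its fixed constants, is compact under pointwise convergence. Hence these minors are bounded away from zero for $\tau$ near $i$.

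Block elimination now gives the $O_\alpha$ and their dual functionals. Each $c_\alpha$ is a bounded combination of the $\lambda_I$ with $\Delta_I\le\Delta_\alpha$. So (a) and (b) follow from (7). By (8), the $O_\alpha$ and $c_\alpha$ depend only on $\tau$. They therefore have definite parity, and they are continuous by compactness.

Finally, $D_k$ raises dimension and preserves parity. It thus maps every $O_\alpha$ other than $O_\sigma$ and $O_\varepsilon$ into $\mathcal I$. This gives (c), and completes (d). ∎

By (c), the functional dual to $1$ is $\mu$. Each $c_\alpha$ is unchanged by reference conditional expectations in finite regions.

We also need full-plane limits for the reference model. Consider a product of translates of $O_\sigma$ and $O_\varepsilon$ at mutual distances of order $D$. By the Markov property, each factor may be replaced by its conditional expectation in a box of radius $cD$. This has size $O(D^{-\Delta_\alpha})$.

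By (b) with $\Delta=1/8$, passing from the plane to a disc of radius $sD$ changes the normalized correlation by $O(s^{-1/8})$. Apply (S) in the disc and let $s\to\infty$. This proves:

**(S′)** Under $\mu$, the normalized mixed correlations of $O_\sigma$ and $O_\varepsilon$ converge to those of nonzero multiples of $\sigma$ and $\varepsilon$, in the coordinate $A_\tau x$.

## 5. The renormalization map

Fix a large integer $L$, and put $\ell_j=qL^j$. Let $\|\cdot\|'$ be the weaker interaction norm with weight $e^{|X|/2}$. An interaction is *centred* if $\mu(\Phi_X)=0$ for all $X$. A "Gibbs measure for $\Phi$" means one for the reference interaction plus $\Phi$. We write $\Sigma J=\sum_XJ_X$ when this sum converges.

### 5.1 One step

For a polymer $X$ at scale $\ell$, let $\bar X$ be the union of the $L\ell$-blocks meeting $X$ and of their neighbours. Then $|\bar X|\le C_0(1+|X|/L)$. We take $L\ge8C_0$.

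Let $P_Y$ be the reference conditional expectation that resamples those sites of $Y$ whose four neighbours all lie in $Y$. Define

$$(\mathcal P\Phi)_Y=\sum_{X:\ \bar X=Y}P_Y\Phi_X .$$

**Lemma 8.** On a complex ball $\|\Phi\|'<\eta_L$ there is an analytic map $\tilde{\mathcal S}$ to interactions at scale $L\ell$, with $\|\tilde{\mathcal S}\Phi\|\le1$. The radius $\eta_L$ does not depend on $\ell$ or $\tau$. The map has the following properties.

1. $\tilde{\mathcal S}(0)=0$ and $D\tilde{\mathcal S}(0)=\mathcal P$.
2. $(\tilde{\mathcal S}\Phi)_Y$ depends only on the $\Phi_X$ with $\bar X\subset Y$. The map preserves reality and commutes with translations by $L\ell\mathbb Z^2$.
3. For real periodic $\Phi$, it preserves the pressure.
4. Let $\Phi$ be real and let $\nu$ be a Gibbs measure for $\Phi$. There is a Gibbs measure $\nu'$ for $\tilde{\mathcal S}\Phi$ such that
$$\nu(e^{\Sigma J})=\nu'\big(e^{\Sigma(\tilde{\mathcal S}(\Phi+J)-\tilde{\mathcal S}\Phi)}\big)$$
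for every small $J$ carried by the polymers meeting some finite set.

*Proof.* Expand $\prod_X(1+(e^{\Phi_X}-1))$, and group the factors whose sets $\bar X$ overlap. For summable $\Phi$ this gives

$$e^{\Sigma\Phi}=\sum_{\{Y_i\}\text{ disjoint}}\ \prod_iM_{Y_i}.$$

Here $M_Y$ is the sum of $\prod(e^{\Phi_X}-1)$ over overlap-connected families with $\bigcup\bar X=Y$.

For small $\eta_L$ and every $L\ell$-block $B$,

$$\sum_{X:\ \bar X\supset B}e^{4|\bar X|}\|e^{\Phi_X}-1\|\le CL^2\|\Phi\|'\le1.$$

Give $X$ the weight $e^{3|\bar X|}\|e^{\Phi_X}-1\|$. By induction on the depth of a spanning tree, the connected families containing $X$ have total weight at most $e^{|\bar X|}$ times the weight of $X$. Hence $\sum_{Y\supset B}e^{3|Y|}\|M_Y\|\le1$.

The same bound holds for the activities $P_YM_Y$, and it implies the Kotecký–Preiss condition [KP]. Take the logarithm of $\sum\prod_iP_{Y_i}M_{Y_i}$ by the cluster expansion, pointwise in the spins. Define $(\tilde{\mathcal S}\Phi)_Y$ as the sum of the clusters with union $Y$. This definition makes sense for all $\Phi$ in the ball. It gives the norm bound, analyticity, and properties 1 and 2.

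Now fix a finite box $\Lambda$ and the spins outside it. Keep only the terms of $\Phi$ meeting $\Lambda$, and let each $P_Y$ resample only sites in $\Lambda$. Call the resulting map $\tilde{\mathcal S}^\Lambda$.

The $Y_i$ are disjoint. By the Markov property, replacing each $M_{Y_i}$ by $P_{Y_i}M_{Y_i}$ does not change the reference expectation of their product. So $\tilde{\mathcal S}^\Lambda$ preserves the partition function for each boundary condition. It obeys the same norm bound as $\tilde{\mathcal S}$, and agrees with it on the polymers inside $\Lambda$. This proves property 3.

For property 4, draw the spins outside $\Lambda$ from $\nu$, and those inside from the Gibbs kernel of $\tilde{\mathcal S}^\Lambda\Phi$. By the DLR equations for $\nu$, this measure satisfies the required identity with $\tilde{\mathcal S}^\Lambda$ in place of $\tilde{\mathcal S}$, once $\Lambda$ is large. Let $\nu'$ be a subsequential limit as $\Lambda\uparrow\mathbb Z^2$. The terms meeting any fixed finite set converge absolutely and uniformly. Hence $\nu'$ is Gibbs, and the identity passes to the limit. ∎

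Let $\mathcal S$ be $\tilde{\mathcal S}$ followed by centring.

### 5.2 Extracting the slow directions

At scale $\ell=\ell_j$, put

$$\hat O_\alpha=L^{j\Delta_\alpha}P_\ell O_\alpha\qquad\text{for }\alpha\in\{\sigma,\varepsilon,T_1,T_2\}.$$

For the four derivative fields, let $\hat O_\alpha$ be $\hat O_\sigma^{\ell e_k}-\hat O_\sigma$ or $\hat O_\varepsilon^{\ell e_k}-\hat O_\varepsilon$. By Theorem 7, these eight functions are uniformly bounded, and $c_\beta(\hat O_\alpha)=L^{j\Delta_\alpha}\delta_{\alpha\beta}$. They are supported in the $7\times7$ square of blocks $X_0$ around the origin.

Let $\mathfrak B_j$ be the space of centred $\ell\mathbb Z^2$-periodic interactions at scale $\ell$. In each translation class of polymers, choose a representative containing $0$. For $\alpha\in\{\sigma,\varepsilon,T_1,T_2\}$, put

$$u^\alpha(\Phi)=L^{-j\Delta_\alpha}\sum_{\text{representatives }X}c_\alpha(\Phi_X).$$

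These functionals are uniformly bounded, by Theorem 7(a). Placing $\hat O_\alpha$ on $X_0$, and extending periodically, gives bounded dual vectors $e^\alpha\in\mathfrak B_j$.

Define $\Pi\Phi$ as the periodic extension of the following terms.

- For each representative $X$, place $\Phi_X-\sum_\alpha L^{-j\Delta_\alpha}c_\alpha(\Phi_X)\hat O_\alpha$ on $X\cup X_0$. The sum is over all eight fields.
- Place $\sum_\alpha u^\alpha(\Phi)\hat O_\alpha$ on $X_0$. The sum is over the four non-derivative fields.

The terms of the first kind lie in $\mathcal I$ and have size at most $C|X|^2\|\Phi_X\|$. Hence $\|\Pi\Phi\|'\le C\|\Phi\|$, with $C$ independent of $L$. The derivative fields that we dropped telescope when summed over translates. So $\Phi$ and $\Pi\Phi$ have the same Gibbs measures and the same pressure.

The renormalization map is

$$\mathcal R_j=\mathcal S\circ\Pi,$$

from a ball in $\mathfrak B_j$ to $\mathfrak B_{j+1}$. Its derivative at $0$ is $\mathcal L_j=\mathcal P\Pi$. We claim that

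$$u^\alpha\circ\mathcal L_j=L^{2-\Delta_\alpha}u^\alpha,\qquad \|\mathcal L_j\Phi\|\le CL^{-1/8}\|\Phi\|\quad\text{if }u(\Phi)=0,\tag{9}$$

with $C$ independent of $L$.

The first identity holds because each translation class splits into $L^2$ classes at the next scale, and the four functionals $c_\alpha$ are invariant under translations by $q\mathbb Z^2$ and under $P_Y$.

If $u(\Phi)=0$, every term $F$ of $\Pi\Phi$ lies in $\mathcal I$. If $F$ is placed on $X$, then Theorem 7(b) gives $\|P_{\bar X}F\|\le C(|X|/L)^{17/8}\|F\|$. Therefore

$$\|\mathcal L_j\Phi\|\le CL^2\sup_X\big[e^{|\bar X|-|X|/2}(|X|/L)^{17/8}\big]\,\|\Pi\Phi\|'\le CL^{-1/8}\|\Phi\|.$$

### 5.3 Observables

For $x\in q\mathbb Z^2$, let $\mathfrak O_j(x)$ be the space of centred interactions at scale $\ell_j$ carried by the polymers containing $x$. For $\alpha\in\{\sigma,\varepsilon\}$, put $u^\alpha(J)=L^{-j\Delta_\alpha}\sum_Xc_\alpha(J_X)$.

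Define $\Pi^x$ as above, using only $\hat O^x_\sigma$, $\hat O^x_\varepsilon$ and the square of blocks around $x$, with no periodic extension. It preserves $\Sigma J$. The same argument, now with $\Delta=9/8$ and without the factor $L^2$, shows that $\mathcal L^x_j=\mathcal P\Pi^x$ satisfies

$$u^\alpha\circ\mathcal L_j^x=L^{-\Delta_\alpha}u^\alpha,\qquad\|\mathcal L_j^xJ\|\le CL^{-9/8}\|J\|\quad\text{if }u(J)=0.\tag{10}$$

Put $\theta=L^{-1/10}$, and fix $L$ so large that $CL^{-1/8}\le\theta/2$ for the constants in (9) and (10). From now on, constants may depend on $L$.

## 6. Critical trajectories

For $\Phi\in\mathfrak B_j$, write $\Phi=\sum_\alpha u^\alpha(\Phi)e^\alpha+\Phi^\perp$.

**Lemma 9.** For small $\eta$, there is a map $f_\tau$ from $\{\Xi\in\ker u\subset\mathfrak B_0:\Xi\text{ real},\ \|\Xi\|\le\eta/2\}$ to $\mathbb R^4$ with the following properties. It vanishes at $0$, has Lipschitz constant $O(\eta)$, and depends continuously on $\tau$. If $u(\Phi_0)=f_\tau(\Phi_0^\perp)$, then the orbit $\Phi_{j+1}=\mathcal R_j\Phi_j$ satisfies

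$$\|\Phi_j\|\le\eta\theta^j\qquad\text{for all }j.\tag{11}$$

*Proof.* Put $\mathcal N_j=\mathcal R_j-\mathcal L_j$. By Cauchy's estimates, $\mathcal N_j$ has Lipschitz constant $O(s)$ on the ball of radius $s$. Given $\Xi$ and a real sequence $(\Phi_j)$ satisfying (11), define

$$u_j^\alpha=-\sum_{k\ge j}L^{-(2-\Delta_\alpha)(k+1-j)}\,u^\alpha(\mathcal N_k\Phi_k),$$

$$\Xi_0=\Xi,\qquad \Xi_{j+1}=\mathcal L_j\Xi_j+\Big(\mathcal L_j\sum_\alpha u_j^\alpha e^\alpha+\mathcal N_j\Phi_j\Big)^{\perp}.$$

Since $\Delta_\alpha\le2$, we have $|u_j|\le C\eta^2\theta^{2j}$. By (9), $\|\Xi_j\|\le(\eta/2+C\eta^2)\theta^j$. So the new sequence $\sum_\alpha u^\alpha_je^\alpha+\Xi_j$ again satisfies (11).

The same estimates show that this map of sequences has Lipschitz constant $O(\eta)$ in the norm $\sup_j\theta^{-j}\|\Phi_j\|$. Its fixed point is an orbit, and depends on $\Xi$ in a Lipschitz way. Set $f_\tau(\Xi)=u_0$.

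For continuity, consider bounded families of interactions in which each term $\Phi_X$ is continuous in the parameters. All our operations preserve this property, since each term of the result is a uniformly convergent series. The property passes to the fixed point. ∎

The next lemma is a form of Levinson's theorem on perturbed linear recursions.

**Lemma 10.** Let $\mathcal L_j:\mathfrak X_j\to\mathfrak X_{j+1}$ be uniformly bounded operators between Banach spaces, and let $m_1>m_2>m_3>0$. Assume:

- There are uniformly bounded functionals $u^1,u^2$ on the $\mathfrak X_j$, with uniformly bounded dual vectors $e^1,e^2$, such that $u^\alpha\circ\mathcal L_j=m_\alpha u^\alpha$.
- On the common kernel of $u^1$ and $u^2$, products of $n$ consecutive $\mathcal L_j$ have norm $O(m_3^n)$.

Let $v^\alpha_j$ be $\mathcal L$-orbits with $u^\beta(v_0^\alpha)=\delta_{\alpha\beta}$. Let $\|\mathcal T_j-\mathcal L_j\|\le C\eta\theta^j$, and let $x_{j+1}=\mathcal T_jx_j$.

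Then $\|v_j^\alpha\|\le Cm_\alpha^j$, and products of $n$ consecutive $\mathcal T_j$ have norm $O(m_1^n)$. Moreover, there are $\theta_1\in[\theta,1)$, a linear functional $z_1=u^1+O(\eta)$ on $\mathfrak X_0$, and a linear functional $z_2=u^2+O(\eta)$ on $\ker z_1$, such that

$$\|x_j-z_1(x_0)v_j^1\|\le C(\theta_1m_1)^j\|x_0\|,$$

$$\|x_j-z_2(x_0)v_j^2\|\le C(\theta_1m_2)^j\|x_0\|\qquad\text{if }z_1(x_0)=0.$$

*Proof.* The vector $v_j^\alpha-m_\alpha^je^\alpha$ lies in the common kernel and obeys the $\mathcal L$-recursion with forcing $O(m_\alpha^j)$. Hence $\|v^\alpha_j\|\le Cm_\alpha^j$.

So $v_j^1$, $v_j^2$ and the common kernel give an invariant splitting with bounded projections. Products of the $\mathcal L_j$ are therefore $O(m_1^n)$. By Gronwall's inequality, so are products of the $\mathcal T_j$.

Let $\|x_0\|=1$, and write $x_j=a_jv_j^1+b_jv_j^2+k_j$ in this splitting. If $\|x_j\|\le Cm^j$ for all $j$, then

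$$|a_{j+1}-a_j|\le C\eta\Big(\frac{\theta m}{m_1}\Big)^j,\qquad|b_{j+1}-b_j|\le C\eta\Big(\frac{\theta m}{m_2}\Big)^j,\qquad\|k_j\|\le C(j+1)\max(m_3,\theta m)^j.$$

Taking $m=m_1$ proves the first estimate, with $z_1=\lim a_j$.

If $z_1(x_0)=0$, then $a_j=O((\theta m/m_1)^j)$. So $m$ can be replaced by any number larger than $\max(\theta m,m_2)$. After finitely many rounds $\theta m<m_2$. The second estimate follows, with $z_2=\lim b_j$. ∎

**Proposition 11.** Suppose that $\Phi_0$ is real and that its orbit satisfies (11), with $\eta$ small. Then both conclusions of Theorem 1 hold for the reference model perturbed by $\Phi_0$.

*Proof.* Let $\nu$ be any Gibbs measure for $\Phi_0$. Take local functions $F_1,\dots,F_n$ and points $x_i\in q\mathbb Z^2$. Place $s_iF_i^{x_i}$ on a square of blocks around $x_i$, and centre it. Call the resulting source $J_0(s)$.

Given $J_j(s)$, first apply $\Pi^{x_i}$ to its coefficient of $s_i$, for each $i$. This does not change $\Sigma J_j(s)$. Then put

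$$J_{j+1}(s)=\mathcal S(\Pi\Phi_j+J_j(s))-\mathcal S(\Pi\Phi_j).$$

By Lemma 8, there are Gibbs measures $\nu_N$ for $\Phi_N$ such that, for small $s$,

$$\nu\big(e^{\sum_is_iF_i^{x_i}}\big)=e^{\kappa_N(s)}\,\nu_N\big(e^{\Sigma J_N(s)}\big).\tag{12}$$

Here $\kappa_N$ collects the constants removed by centring. It does not depend on $\nu$.

Let $J_j^I$ be the coefficient of $\prod_{i\in I}s_i$ in $J_j(s)$. It is carried by polymers containing every $x_i$ with $i\in I$. The chain rule and Cauchy's estimates give $\|J^I_j\|\le C^{j+1}$, and the same bound holds before centring. Here $C$ depends on $n$ and on the $F_i$.

The coefficient $J^{\{i\}}_j\in\mathfrak O_j(x_i)$ evolves by the linear map

$$D\mathcal S(\Pi\Phi_j)\,\Pi^{x_i}=\mathcal L_j^{x_i}+O(\eta\theta^j).$$

By (10), Lemma 10 applies with $(m_1,m_2,m_3)=(L^{-1/8},L^{-1},\theta L^{-1})$. We take for $v^1,v^2$ the orbits of $O^{x_i}_\sigma$ and $O^{x_i}_\varepsilon$. This gives functionals $z_1^x(F)$ and $z_2^x(F)$, with bounds uniform in $x$. We obtain

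$$\Sigma J_N^{\{i\}}=z_{(i)}V_i+O(\theta_1^N\ell_N^{-\Delta_i}),\qquad\|V_i\|\le C\ell_N^{-\Delta_i}.\tag{13}$$

Here $(z_{(i)},O_i,\Delta_i)$ is $(z_1^{x_i}(F_i),O_\sigma,\frac18)$. If $z^{x_i}_1(F_i)=0$, it may instead be taken to be $(z_2^{x_i}(F_i),O_\varepsilon,1)$. The function $V_i$ is $\Sigma v_N^1$ or $\Sigma v_N^2$, respectively. By construction it is supported in a box of radius $C\ell_N$ around $x_i$. Given the spins outside that box, it has the same reference conditional expectation as $O_i^{x_i}$.

*Uniqueness.* For $n=1$, (12) and (13) give $\nu(F)=\lim_N\kappa_N'(0)$. So $\nu$ is unique, and hence invariant under $q\mathbb Z^2$.

*Correlations.* Let the mutual distances of the $x_i$ be of order $D$. Choose $N$ with $\ell_N\le D/\log^2D<\ell_{N+1}$.

At each scale $j\le N$, a polymer containing two of the points has at least $c\log^2D$ blocks. So the coefficients of $\Sigma J_N$ and $\kappa_N$ with $|I|\ge2$ are $O(C^Ne^{-c\log^2D})$. This is smaller than any power of $D$. Up to such errors, (12) identifies the centred mixed moment of the $F_i^{x_i}$ under $\nu$ with that of the $\Sigma J_N^{\{i\}}$ under $\nu_N$.

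Next let $G$ be supported in a box of radius $CD$. Apply the DLR equations for $\nu_N$ in the concentric box of radius $D\theta^{-N/3}$. The terms of $\Phi_N$ meeting this box have total size $O(\theta^{N/3}\log^4D)$. Together with Theorem 7(b) for $\Delta=1/8$, this gives

$$|\nu_N(G)-\mu(G)|\le CD^{-c}\|G\|.$$

Finally, the Markov property gives $\mu(V_i)=0$ and $\mu(\prod V_i)=\mu(\prod O_i^{x_i})$. Combining these facts with (13),

$$\nu\Big(\prod_i\big(F_i^{x_i}-\nu(F_i)\big)\Big)=\prod_iz_{(i)}\cdot\mu\Big(\prod_iO_i^{x_i}\Big)+O\big(D^{-\sum_i\Delta_i-c}\big).\tag{14}$$

*The amplitudes do not depend on $x$.* Fix $w\in q\mathbb Z^2$. Translation invariance of $\nu$, together with (14) and (S′), gives

$$z_1^{x+w}(F)\,z_1^{y+w}(\sigma_0)-z_1^x(F)\,z_1^y(\sigma_0)\to0\qquad\text{as }y\to\infty.$$

Note that $z_1^x(\sigma_0)=1+O(\eta)$. Take $F=\sigma_0$, and put $r_x=z_1^{x+w}(\sigma_0)/z_1^x(\sigma_0)>0$. Then $r_y\to1/r_x$ for every $x$. This forces $r\equiv1$. It follows that $z_1^{x+w}(F)=z_1^x(F)$ for all $F$.

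The same argument applies to $z_2$. In place of $\sigma_0$ use $O_\varepsilon-\frac{z_1(O_\varepsilon)}{z_1(\sigma_0)}\sigma_0$, for which $z_1=0$ and $z_2^x=1+O(\eta)$.

Now (14) and (S′) prove the proposition, with $Z_\sigma$ and $Z_\varepsilon$ nonzero multiples of $z_1$ and $z_2$. ∎

## 7. Proof of Theorem 1

Lemma 9 imposes four conditions. We must meet them using the two physical parameters $\beta,h$ and the complex parameter $\tau$.

Let $W$ be a small periodic perturbation of the critical square-lattice model. Write the perturbed model as the reference model at $\tau$ plus a centred interaction $\Phi_0(\tau,W)\in\mathfrak B_0$. Put

$$\Psi(\tau,W)=u(\Phi_0)-f_\tau(\Phi_0^\perp)\in\mathbb R^4.$$

If $\Psi(\tau,W)=0$, then Proposition 11 applies.

We temporarily add two more couplings. For $v=(b,h,g_1,g_2)$ and $\beta=\beta_0+b$, let $w(v)$ be the sum of all translates of

$$h\sigma_0+bE+\beta\big(g_1t_1+g_2^+d_++g_2^-d_-\big),\qquad g_2^\pm=\max(\pm g_2,0).$$

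In the basis $\sigma_0,E,t_1,t_2$ of Theorem 7(d), this function has coordinates

$$\big(h,\ b+\tfrac12\varkappa\beta|g_2|,\ \beta g_1,\ \tfrac12\beta g_2\big).$$

So at $\tau=i$ the map $v\mapsto u(w(v))$ is a bi-Lipschitz homeomorphism between neighbourhoods of $0$.

The map $v\mapsto\Psi(\tau,U+w(v))$ differs from this one by a map whose Lipschitz constant is small when $\eta$ and $|\tau-i|$ are small. Its value at $v=0$ tends to $0$ as $(\tau,U)\to(i,0)$. By the contraction principle, the equation

$$\Psi(\tau,U+w(v))=0$$

has a unique small solution $v(\tau,U)$. This solution is continuous, and $v(i,0)=0$. Let $g(\tau,U)=(g_1,g_2)$ be its last two components. It remains to find $\tau$ with $g(\tau,U)=0$.

**The map $\tau\mapsto g(\tau,0)$ is injective.** For $U=0$, the model with parameters $v(\tau,0)$ is a finite-range ferromagnet with field $h$. Its couplings are $\beta(1\pm g_1)$ on the horizontal and vertical edges, and $\beta g_2^\pm$ on the diagonals. By Proposition 11 it has a unique Gibbs measure, with truncated two-point function asymptotic to a positive multiple of $|A_\tau x|^{-1/4}$ on $q\mathbb Z^2$.

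For $h\ne0$, the GHS inequality makes the susceptibility finite. Hence $h=0$. Below the critical value of $\beta$, correlations decay exponentially [ABF]. Above it, the Gibbs measure is not unique. Hence $\beta$ is the critical value for the given $g$.

So $g$ determines the model. The model determines $|A_\tau x|$ up to a constant factor, and this determines $\tau$. The map is therefore injective.

A continuous injection of a planar disc has local degree $\pm1$. Thus $g(\cdot,0)$ has winding number $\pm1$ about $0$ along every small circle around $i$. Fix such a circle. For $\|U\|$ small, $g(\cdot,U)$ has the same winding number, so it vanishes at some $\tau$ inside.

At this $\tau$, put $(\beta_c,h_c)=(\beta_0+b,h)$. The auxiliary couplings vanish, and Proposition 11 applies to the model (1). The circle may be shrunk as $\|U\|\to0$, so $(\beta_c,h_c,\tau)\to(\beta_0,0,i)$. ∎

## 8. Proof of Theorem 2

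Let $\Phi_j$ be the critical orbit just found, and let

$$\mathcal T_j=D\mathcal R_j(\Phi_j)=\mathcal L_j+O(\eta\theta^j).$$

By (9), products of the $\mathcal L_j$ are bounded on $\ker u^\sigma\cap\ker u^\varepsilon$. So Lemma 10 applies with $(m_1,m_2,m_3)=(L^{15/8},L,1)$.

Let $\mathbf M,\mathbf E\in\mathfrak B_0$ be the centred versions of $\sum_x\sigma_x$ and $\sum_{x\sim y}\sigma_x\sigma_y$. By parity, $u^\varepsilon(\mathbf M)=u^\sigma(\mathbf E)=0$. The numbers $u^\sigma(\mathbf M)$ and $u^\varepsilon(\mathbf E)$ are nonzero, because they are nonzero at $\tau=i$.

Lemma 10 therefore gives $k_1,k_2=1+O(\eta)$ and $k_3=O(\eta)$ such that:

- the $\mathcal T$-orbit of $k_2\mathbf M$ differs from the $\mathcal L$-orbit of $\mathbf M$ by $O(\theta_1^jL^{15j/8})$;
- the $\mathcal T$-orbit of $k_1\mathbf E+k_3\mathbf M$ differs from the $\mathcal L$-orbit of $\mathbf E$ by $O(\theta_1^jL^j)$.

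**Comparing two orbits.** For complex $t,h$, let $\Phi_j(t,h)$ be the nonlinear orbit of

$$\Phi_0+k_1t\,\mathbf E+(k_2h+k_3t)\mathbf M,$$

and let $\Phi'_j(t,h)$ be the nonlinear orbit of $t\mathbf E+h\mathbf M$. Put $s_j=L^j(|t|+|h|^{8/15})$.

While $s_j\le1$, the parts of the two orbits that are linear in $(t,h)$ are $O(s_j)$, and they differ by $O(\theta_1^js_j)$. Let $w_j$ and $w_j'$ be what remains after subtracting the constant and linear parts. Duhamel's formula gives

$$\|w_j\|\le C\sum_{k<j}L^{15(j-k)/8}(s_k+\|w_k\|)^2,$$

and the same for $w'_j$. Since $2>15/8$, induction gives $\|w_j\|,\|w_j'\|\le Cs_j^2$ as long as $s_j\le s_*$, a small constant. In particular, both orbits are defined in that range.

Subtracting the two recursions, and using Cauchy's estimates,

$$\|w_j-w_j'\|\le C\sum_{k<j}L^{15(j-k)/8}\big(\theta_1^ks_k^2+s_k\|w_k-w_k'\|\big).$$

Since $\theta_1L^{1/8}>1$, a second induction gives $\|w_j-w'_j\|\le C\theta_1^js_j^2$, after decreasing $s_*$. Therefore

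$$\|\Phi_j(t,h)-\Phi_j'(t,h)\|\le C\theta_1^j\qquad\text{whenever }s_j\le s_*.\tag{15}$$

**Comparing the pressures.** One renormalization step changes the pressure only through the constants removed by centring. Their sum per block is a bounded analytic function of the interaction. Also, the pressure at scale $\ell_N$ is Lipschitz in the interaction, with constant $\ell_N^{-2}$.

Take $(t,h)\ne0$ real and small, and let $N$ be the last index with $s_N\le s_*/10$. Up to an affine function of $(t,h)$ coming from the initial centring, the difference of the two pressures in Theorem 2 is

$$\sum_{j<N}L^{-2j}\pi_j(t,h)+O(L^{-2N}\theta_1^N).$$

By (15), each $\pi_j$ is analytic and $O(\theta_1^j)$ on the complex domain $s_j<s_*$.

Let $\pi_j^0$ be the part of the Taylor series of $\pi_j$ in the monomials $1,t,t^2,h$. Give $t$ weight $1$ and $h$ weight $15/8$. Every other monomial has weight at least $23/8$. Cauchy's estimates give

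$$|\pi_j-\pi_j^0|\le C\theta_1^js_j^{23/8}\quad(j<N),\qquad|\pi^0_j|\le C\theta_1^j(1+s_j^2)\quad(\text{all }j).$$

Since $\theta_1L^{7/8}>1$, it follows that

$$\sum_{j<N}L^{-2j}\pi_j=\sum_{j\ge0}L^{-2j}\pi_j^0+O(L^{-2N}\theta_1^N).$$

The series on the right converges to a fixed linear combination of $1,t,t^2,h$. Finally, $L^{-N}$ is of order $|t|+|h|^{8/15}$. This proves the theorem, with $c=\log(1/\theta_1)/\log L$. ∎
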